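\documentclass[11pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Question}[Theorem]{Question}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Remark}[Theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\p}{\partial}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\begin{document}

\title[The Stone-Weierstrass theorem in quantum control]{The Stone-Weierstrass theorem and the control of a trapped quantum particle}
\author{Claude}
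\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the potential wells in which a quantum particle can be steered by a uniform electric field. For Schr\"odinger operators on $\R^n$ with discrete spectrum, whose potential is bounded below and is tempered if $n \geq 2$, approximate controllability fails exactly when the potential is quadratic or the variables separate. We also prove the assertion of Lloyd and Braunstein that Gaussian gates become universal when any polynomial Hamiltonian of degree at least three is added, and we extend it to all non-Gaussian gates that take Schwartz functions to states of finite energy. Both proofs locate an algebra in a closed span of products and apply the Stone-Weierstrass theorem. No information on spectral gaps or eigenfunctions is needed.
\end{abstract}

\maketitle

\section{Introduction} \label{sec_intro}

This paper concerns the controllability of the Schr\"odinger equation
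\begin{equation} \label{eq_main}
i \p_t \psi = (-\Delta + V(x) + u(t) \cdot x) \psi \quad \text{in } \R^n.
\end{equation}
The equation describes a particle held in a potential well $V$ and driven by a uniform electric field $u(t) \in \R^n$. After a change of variables it also describes a well that is moved rigidly \cite{Rou03}. It is one of the basic models of quantum control.

Let $V \in L^2_{\mathrm{loc}}(\R^n)$ be real and bounded below. For $u \in \R^n$ the operator $-\Delta + V + u \cdot x$ is essentially self-adjoint on $C_c^\infty(\R^n)$ by the Faris-Lavine theorem \cite[Theorem X.38 and its corollary]{RS}. We call its closure $H_u$ and put $H = H_0$. The propagators of \eqref{eq_main} for piecewise constant controls form the set
\[
\cR = \{ e^{-it_N H_{u_N}} \cdots e^{-it_1 H_{u_1}} \,:\, t_j > 0, \ u_j \in \R^n, \ N \geq 1 \}.
\]
This is a subset of the unitary group $\cU$ of $L^2(\R^n)$, which will always carry the strong operator topology. The equation is \emph{approximately controllable} if $\cR \psi_0$ is dense in the unit sphere of $L^2(\R^n)$ for each unit vector $\psi_0$.

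\begin{Question}[Potential wells] \label{q_wells}
Suppose that $H$ has discrete spectrum. For which $V$ is \eqref{eq_main} approximately controllable?
\end{Question}

The harmonic oscillator is not controllable \cite{MR04}. On the other hand, approximate controllability holds under nonresonance conditions on the eigenvalues combined with conditions on matrix elements of the control \cite{CMSB09, BCCS12, BCS14}, and such conditions are generic \cite{MS10}. For a given well they are hard to check unless the spectrum is explicit. There are also results for the infinite square well in one dimension \cite{BC06} and for generic potentials in bounded domains \cite{Ner10}. If one may switch on the additional potential $e^{-|x|^2/2}$ with arbitrary strength, approximate controllability holds in small time for a large class of $V$ \cite{BP24}. We are not aware of an earlier necessary and sufficient condition for \eqref{eq_main}, even when $n=1$.

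A closely related question comes from quantum computation with continuous variables. Write $D = -i\nabla$. A \emph{quadratic Hamiltonian} is the Weyl quantization $q(x,D)$ of a real polynomial of degree $\leq 2$, and the \emph{Gaussian gates} are the finite products of operators $e^{iq(x,D)}$.

\begin{Question}[Non-Gaussian gates] \label{q_gates}
Do the Gaussian gates, together with one non-Gaussian gate or the evolution of one nonquadratic Hamiltonian, generate a dense subgroup of $\cU$?
\end{Question}

Lloyd and Braunstein \cite{LB99} asserted that any polynomial Hamiltonian of degree $\geq 3$ gives universality. Their argument is a computation with commutators, and it does not address the fact that the operators it produces need not be essentially self-adjoint. Lie algebraic criteria under assumptions on domains are studied in \cite{WTL06}. It is proved in \cite{ABC25} that polynomial Hamiltonians are universal when the polynomial may depend on the target. The analogous statement for qubits and Clifford gates is a theorem of \cite{NRS01}.

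The methods in these works include
\begin{itemize}
\item resonant averaging and Galerkin approximation \cite{CMSB09, BCCS12, BCS14};
\item moment problems and Lyapunov functions \cite{BC06, Ner10};
\item saturation, starting from explicit trigonometric or Hermite functions \cite{DN25, BP24}.
\end{itemize}
They rely on spectral information or on special control potentials, and Question \ref{q_wells} provides neither.

We use instead an idea of Liimatainen and Salo \cite{LS24} from the Calder\'on problem. To show that a family of products is complete, they look for an algebra inside its closed span and apply the \emph{Stone-Weierstrass theorem}. In our setting the products are $\nabla f \cdot \nabla g$, where $f$ and $g$ are phases that the controlled evolution can imprint on a wave function. Once an algebra has been found, it only remains to decide whether it separates points, and this turns into a simple condition on $V$.

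\begin{Definition}
A real function $V \in L^2_{\mathrm{loc}}(\R^n)$ is a \emph{well} if it is bounded below and $H$ has compact resolvent. It is \emph{separable} if $V(x'+x'') = V_1(x') + V_2(x'')$ almost everywhere, for $x' \in E$ and $x'' \in E^\perp$, where $E \subset \R^n$ is a subspace with $0 < \dim E < n$.
\end{Definition}

The resolvent is compact for instance when $V(x) \to \infty$ as $|x| \to \infty$. The following theorem answers Question \ref{q_wells} for all wells on the line, and for all tempered wells in higher dimensions.

\begin{Theorem} \label{thm_wells}
Let $V$ be a well in $\R^n$. If $n \geq 2$, assume that $V$ is a tempered distribution. Then these conditions are equivalent:
\begin{enumerate}
\item[(a)] Equation \eqref{eq_main} is approximately controllable.
\item[(b)] The set $\cR$ is dense in $\cU$.
\item[(c)] $V$ is neither a polynomial of degree $\leq 2$ nor separable.
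\end{enumerate}
\end{Theorem}

Thus on the line the harmonic oscillator is the only well that cannot be controlled. The theorem applies to $x^4$, $(x^2-1)^2$, $|x|$ and $x^2 + \cos x$, and to $|x|^4$ in any dimension, in spite of the multiple eigenvalues caused by rotational symmetry. By (b), one control takes any finite orthonormal family close to any other of the same size.

For perturbations of a harmonic trap the number of controls can be reduced, under the Kalman condition for the classical oscillator.

\begin{Corollary} \label{cor_kalman}
Let $V = \frac12 Qx \cdot x + V_0$, where $Q$ is symmetric and positive definite, and $V_0$ is real, nonconstant and bounded below with $\sup_a \|V_0\|_{L^2(B(a,1))} < \infty$. Assume that $V$ is not separable. If a subspace $F \subset \R^n$ satisfies
\[
F + QF + \cdots + Q^{n-1}F = \R^n,
\]
then the propagators of \eqref{eq_main} with $u(t) \in F$ are dense in $\cU$.
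\end{Corollary}

For example, if $Q$ has simple eigenvalues and $V_0 \neq 0$ is bounded with compact support, then one scalar control is enough.

Our second theorem concerns Question \ref{q_gates}. We denote the Schwartz space by $\cS$, and we say that $\psi \in L^2$ has \emph{finite energy} if $x_j \psi, D_j \psi \in L^2$ for all $j$.

\begin{Theorem} \label{thm_gates}
Let $G$ be a closed subgroup of $\cU$ that contains the Gaussian gates. Then $G = \cU$ in each of the following cases:
\begin{enumerate}
\item[(a)] $G$ contains $e^{itB}$ for all $t \in \R$, where $B$ is self-adjoint, its domain contains $\cS$, and $B|_{\cS}$ is not a quadratic Hamiltonian.
\item[(b)] $G$ contains a non-Gaussian gate $U$ such that $U\psi$ has finite energy for all $\psi \in \cS$.
\end{enumerate}
\end{Theorem}

Part (a) covers every self-adjoint extension of every polynomial Hamiltonian of degree $\geq 3$, and so it proves the assertion of \cite{LB99}. Part (b) needs just one gate and its inverse.

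The step common to our approach and \cite{LS24} is short, and we give it here. Write $e_\xi(x) = e^{i\xi \cdot x}$. The dot product is always bilinear.

\begin{Definition}
A complex subspace $L \subset C^\infty(\R^n)$ is \emph{admissible} if
\begin{enumerate}
\item[(i)] it contains the affine functions and is invariant under translations and complex conjugation;
\item[(ii)] $\nabla f \cdot \nabla g \in L$ whenever $f, g \in L$;
\item[(iii)] it contains each smooth function that is a locally uniform limit of its elements.
\end{enumerate}
\end{Definition}

An admissible space need not be an algebra. Two examples are the polynomials of degree $\leq 2$ and the sums $f(x') + g(x'')$, which correspond to the two exceptions in Theorem \ref{thm_wells}. However, a single exponential in $L$ produces an algebra.

\begin{Proposition} \label{prop_algebra}
Let $L$ be admissible and let $e_\xi \in L$, where $\xi \in \R^n \setminus \{0\}$. Put
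\[
A_\xi = \{ f \in C^\infty(\R^n) \,:\, e_{k\xi} f \in L \text{ for all } k \in \Z \}.
\]
Then $e_\xi \in A_\xi \subset L$, and $A_\xi$ is the algebra of all smooth $\Pi$-periodic functions for some closed subgroup $\Pi \subset \R^n$.
\end{Proposition}

\begin{proof}
Since $\nabla e_{k\xi} \cdot \nabla e_\xi = -k|\xi|^2 e_{(k+1)\xi}$, induction and conjugation give $e_{k\xi} \in L$ for all $k \in \Z$. Hence $1, e_\xi \in A_\xi$. If $f, g \in A_\xi$ and $k \in \Z$, then
\[
l^{-2} \, \nabla (e_{(k+l)\xi} f) \cdot \nabla (e_{-l\xi} \, g) \to |\xi|^2 e_{k\xi} fg
\]
locally uniformly as the integer $l$ tends to infinity. So $fg \in A_\xi$, and $A_\xi$ is a unital algebra. It inherits from $L$ the property (iii) and the invariance under translations and conjugation.

Let $\Pi$ be the closed group of common periods of the functions in $A_\xi$. If $f(x) = f(y)$ for all $f \in A_\xi$, then $x - y \in \Pi$ by translation invariance. This says that $A_\xi$ separates the points of $\R^n/\Pi$. The Stone-Weierstrass theorem on compact subsets of $\R^n/\Pi$, together with (iii), completes the proof.
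\end{proof}

\begin{Remark}
Some ingredients of our proofs are known. Conjugation of $H$ by $e^{if}$ was used to generate the phase $|\nabla f|^2$ by Duca and Nersesyan \cite{DN25}, and to generate the flow of $\nabla f$ by Beauchard and Pozzoli \cite{BP24}. Reversing time by recurrence is standard, and strongly closed dynamical groups appear for example in \cite{Key18}. A theorem of Stone-Weierstrass type was recently used for saturation on compact manifolds in \cite{BDP26}. In our problem the control potentials generate only the affine functions, and everything else has to be extracted from an arbitrary fixed $V$.
\end{Remark}

The paper has four further sections. Section \ref{sec_products} shows that admissible spaces contain exponentials. Section \ref{sec_groups} attaches an admissible space to a closed subgroup of $\cU$. Theorem \ref{thm_wells} and Corollary \ref{cor_kalman} are proved in Section \ref{sec_wells}, and Theorem \ref{thm_gates} in Section \ref{sec_gates}.

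\section{Products of gradients} \label{sec_products}

Here we find the exponential required in Proposition \ref{prop_algebra}. Note that an admissible space is invariant under differentiation, because $\p_j f = \nabla f \cdot \nabla x_j$.

\begin{Proposition} \label{prop_exp}
Let $L$ be admissible, and suppose that $f \in L$ is not a polynomial of degree $\leq 2$. If $n \geq 2$, assume that $f$ has polynomial growth. Then $e_\xi \in L$ for some $\xi \in \R^n \setminus \{0\}$.
\end{Proposition}

\begin{proof}
Let $L^\perp$ be the space of compactly supported complex measures that annihilate $L$. For $\mu \in L^\perp$ consider the entire function
\[
m_\mu(\zeta) = \int e^{\zeta \cdot x} \,d\mu(x), \qquad \zeta \in \C^n.
\]
By (iii) and the Hahn-Banach theorem in $C(\R^n)$, we have $e^{\zeta \cdot x} \in L$ if and only if $\zeta$ is a common zero of all $m_\mu$. We first show that there is a common zero $\zeta \neq 0$.

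Suppose that $L$ contains a polynomial of degree $d \geq 3$. We may take it to be real, and then the square of its gradient has degree $2d-2 > d$. Thus $L$ contains polynomials of arbitrarily high degree. Let $J$ be the ideal generated by the $m_\mu$ in the ring of holomorphic germs at $0 \in \C^n$. If $p \in L$ is a polynomial and $a$ is such a germ, the Leibniz rule gives
\[
p(\p_\zeta)(a m_\mu)(0) = \sum_\alpha \frac{\p^\alpha a(0)}{\alpha!} \int \p^\alpha p \,d\mu = 0.
\]
If $J$ contained all monomials of degree $\geq N$, every such $p$ would have degree $< N$. So $J$ contains no power of the maximal ideal. By the local analytic Nullstellensatz, its zero set has positive dimension at $0$. This set therefore contains the germ of a nonconstant holomorphic curve $\gamma$ with $\gamma(0) = 0$ (see \cite[Chapter III]{GR65}). Fix a disc about $0$ on which $\gamma$ is defined. Each $m_\mu \circ \gamma$ vanishes near $0$, hence on the whole disc, and we obtain a common zero $\zeta \neq 0$.

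Next suppose that $f$ has polynomial growth and is not a polynomial. Then the support of $\hat f$ contains a point $\xi \neq 0$. For $\mu \in L^\perp$ we have $\int f(x+a) \,d\mu(x) = 0$ for all $a \in \R^n$. The Fourier transform in $a$ gives $m_\mu(i\,\cdot\,) \hat f = 0$, and so $m_\mu(i\xi) = 0$.

The remaining case is $n=1$ with no growth assumption. A theorem of Schwartz \cite{Sch47} states that a closed translation invariant subspace of $C(\R)$ is the closed span of the functions $x^k e^{\zeta x}$ that it contains. Apply this to the closure of $L$. These functions lie in $L$ by (iii), and one of them must have $\zeta \neq 0$ or $k \geq 3$. If $\zeta \neq 0$, applying $(\p - \zeta)^k$ gives $e^{\zeta x} \in L$. If $\zeta = 0$, we are in the polynomial case treated above.

We now have $e^{\zeta \cdot x} \in L$ with $\zeta \neq 0$. If $\zeta$ is purely imaginary, we are done. Otherwise put $\eta = 2 \re \zeta \neq 0$. Then
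\[
\nabla e^{\zeta \cdot x} \cdot \nabla e^{\bar\zeta \cdot x} = |\zeta|^2 e^{\eta \cdot x}, \qquad \nabla e^{k\eta \cdot x} \cdot \nabla e^{\eta \cdot x} = k|\eta|^2 e^{(k+1)\eta \cdot x}.
\]
Hence $L$ contains the algebra of polynomials in $e^{\eta \cdot x}$. By the Stone-Weierstrass theorem on compact intervals and (iii), it contains all smooth functions of $\eta \cdot x$, and in particular $e_\eta$.
\end{proof}

\section{Closed groups of unitary operators} \label{sec_groups}

Let $G$ be a closed subgroup of $\cU$. A self-adjoint operator $B$ is a \emph{generator of $G$} if $e^{itB} \in G$ for all $t \in \R$. We wish to take linear combinations and limits of generators without checking self-adjointness along the way.

\begin{Definition}
Let $\cD \subset L^2(\R^n)$ be a dense subspace. Equip the space of linear maps $C: \cD \to L^2$ with the seminorms $\|C\psi\|$, $\psi \in \cD$. We denote by $\ft(\cD)$ the closed real span of the maps $B|_{\cD}$, where $B$ is a generator of $G$ whose domain contains $\cD$.
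\end{Definition}

If $g \in G$ and $g\cD = \cD$, then conjugation by $g$ preserves $\ft(\cD)$. Being closed, $\ft(\cD)$ also contains averages of continuous families of its elements over compact parameter sets.

\begin{Proposition} \label{prop_trotter}
If $B \in \ft(\cD)$ is essentially self-adjoint, then its closure is a generator of $G$.
\end{Proposition}

\begin{proof}
We use the following form of the Trotter-Chernoff theorem \cite[Chapter 1, Theorem 6.5]{EK86}. If $g_k$ are contractions, $t_k \downarrow 0$, and $t_k^{-1}(g_k - I)\psi \to i\bar B\psi$ for all $\psi$ in a core of the self-adjoint operator $\bar B$, then $g_k^{\lfloor t/t_k \rfloor} \to e^{it\bar B}$ strongly for $t \geq 0$.

Take a sequence $(\psi_j)$ that is dense in $\cD$ for the graph norm of $B$. Its span is a core. Given $k$, there are generators $B_1, \ldots, B_m$ of $G$, defined on $\cD$, with
\[
\| (B_1 + \cdots + B_m - B)\psi_j \| < 1/k, \qquad j \leq k.
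\]
The curve $g(t) = e^{itB_1} \cdots e^{itB_m}$ lies in $G$, and for $\psi \in \cD$
\[
\frac{g(t) - I}{t}\psi = \sum_{l=1}^m e^{itB_1} \cdots e^{itB_{l-1}} \frac{e^{itB_l} - I}{t} \psi \to i\sum_{l=1}^m B_l \psi \quad \text{as } t \to 0.
\]
Thus $g_k = g(t_k)$ has the required properties if $t_k$ is small enough. Since $G$ is a closed group, $e^{it\bar B} \in G$ for all $t$.
\end{proof}

From now on $\ft = \ft(C_c^\infty(\R^n))$. We identify functions with multiplication operators and put
\begin{equation} \label{eq_L}
L = \{ f \in C^\infty(\R^n) \,:\, \re f, \im f \in \ft \}.
\end{equation}
Any real $f \in L$ is essentially self-adjoint on $C_c^\infty$, so it is a generator of $G$. For a diffeomorphism $\Phi$ of $\R^n$ we define a unitary operator, preserving $C_c^\infty$, by
\[
T_\Phi \psi = |\det \Phi'|^{1/2} \, \psi \circ \Phi.
\]
The next result is a version of the saturation arguments in \cite{DN25, BP24}.

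\begin{Proposition} \label{prop_phases}
Suppose that $H = -\Delta + V$ belongs to $\ft$, where $V \in L^2_{\mathrm{loc}}$ is real.
\begin{enumerate}
\item[(a)] If $f, g \in L$, then $\nabla f \cdot \nabla g \in L$.
\item[(b)] If $f \in L$ is real and $\nabla f$ is bounded, then $T_{\Phi_t} \in G$, where $\Phi_t$ is the flow of $\nabla f$.
\item[(c)] If $x_1, \ldots, x_n \in L$, then $G$ contains all translations and $L$ is admissible.
\end{enumerate}
\end{Proposition}

\begin{proof}
For real $f \in L$ the space $\ft$ contains
\[
e^{\mp if} H e^{\pm if} = H \pm 2X_f + |\nabla f|^2, \qquad X_f = -i\big(\nabla f \cdot \nabla + \tfrac12 \Delta f\big).
\]
Adding and subtracting gives $|\nabla f|^2 \in \ft$ and $X_f \in \ft$. Polarization proves (a). The unitary group $T_{\Phi_t}$ preserves $C_c^\infty$ and has derivative $iX_f$ there. Hence $X_f$ is essentially self-adjoint and generates this group \cite[Theorem VIII.10]{RS}, and (b) follows from Proposition \ref{prop_trotter}.

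In (c) the translations come from (b) with linear $f$, and the constants from $|\nabla x_1|^2 = 1$. Conjugation by translations shows that $L$ is translation invariant. The other properties follow from (a) and \eqref{eq_L}.
\end{proof}

To pass from phases to arbitrary unitary operators we use a second algebra, this time a noncommutative one. For $z = (\xi, a) \in \R^{2n}$ let $W(z) = e^{i(\xi \cdot x + a \cdot D)}$ be the Weyl operator.

\begin{Proposition} \label{prop_full}
If $L = C^\infty(\R^n)$ and $\Delta \in \ft$, then $G = \cU$.
\end{Proposition}

\begin{proof}
Let $\mathcal{B}$ be the complex space of bounded operators whose real and imaginary parts lie in $\ft(L^2)$. It is invariant under conjugation by $G$ and contains $W(\xi,0) = e_\xi$ for all $\xi$. By Proposition \ref{prop_trotter}, $G$ contains $e^{it\Delta}$ and $e^{iq}$, where $q(x) = \frac12 Sx \cdot x$ and $S$ is any real symmetric matrix. We have
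\[
e^{-i\Delta/2} W(a,0) e^{i\Delta/2} = W(a,a), \qquad e^{-iq} W(a,a) e^{iq} = W(a+Sa, a).
\]
When $a \neq 0$ the vector $Sa$ is arbitrary, so $\mathcal{B}$ contains all Weyl operators.

The span of the Weyl operators is an irreducible unital $*$-algebra. By the density theorems of von Neumann and Kaplansky, its self-adjoint elements are strongly dense in the bounded self-adjoint operators. Hence every bounded self-adjoint $B$ lies in $\ft(L^2)$, and $e^{iB} \in G$ by Proposition \ref{prop_trotter}. Every unitary operator has this form.
\end{proof}

\section{Potential wells} \label{sec_wells}

The algebra $A_\xi$ may a priori consist of periodic functions, or of functions of only some of the variables. We will exclude this by showing that it contains certain derivatives of $V$. For that purpose a part of the kinetic energy is split off from $H$ by rapidly oscillating diffeomorphisms.

\begin{proof}[Proof of Theorem \ref{thm_wells}]
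Clearly (b) implies (a). Step 1 shows that (a) implies (c), and Steps 2--5 show that (c) implies (b).

\smallskip
\textbf{Step 1.\ The two obstructions:}
If $V$ is a polynomial of degree $\leq 2$, the propagators are Gaussian gates. They preserve the class of functions $\psi = e^{-Zx \cdot x + b \cdot x + c}$, with $Z$ complex symmetric and $\re Z > 0$ \cite[Chapter 4]{Fol89}. For such functions
\[
\int \psi(x) \overline{\psi(-x)} \,dx = e^{2\re c} \int e^{-2(\re Z) x \cdot x + 2i (\im b) \cdot x} \,dx > 0.
\]
The left hand side equals $-1$ for an odd unit vector, so these cannot be approximated.

If $V$ is separable, each $H_u$ is the sum of an operator in $x'$ and an operator in $x''$. The propagators then preserve the products $\psi_1(x')\psi_2(x'')$, which form a proper closed subset of the unit sphere.

\smallskip
\textbf{Step 2.\ Passing to a group:}
Assume (c). The closure $\overline{\cR}$ of $\cR$ in $\cU$ is a semigroup containing the identity, so
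\[
G = \{ g \in \overline{\cR} \,:\, g^{-1} \in \overline{\cR} \}
\]
is a closed subgroup. It suffices to prove that $G = \cU$.

Since $H$ has a basis of eigenvectors, Dirichlet's approximation theorem gives $t_k \to \infty$ with $e^{-it_k H} \to I$ strongly. Thus $e^{itH} = \lim e^{-i(t_k - t)H}$ lies in $\overline{\cR}$ for all real $t$, and $H$ is a generator of $G$. Moreover, as $t \downarrow 0$ the operators $tH_{\xi/t}$ converge to $\xi \cdot x$ on the common core $C_c^\infty$. It follows that $e^{-itH_{\xi/t}} \to e^{-i\xi \cdot x}$ strongly for each $\xi \in \R^n$ \cite[Theorems VIII.21 and VIII.25]{RS}. So $x_1, \ldots, x_n$ are generators too. By Proposition \ref{prop_phases}, $G$ contains the translations and the space $L$ in \eqref{eq_L} is admissible.

\smallskip
\textbf{Step 3.\ An exponential in $L$:}
Let $\rho \in C_c^\infty(\R^n)$ be real with integral $1$, and put $V_\rho = \rho * V$. Conjugating $H$ by translations and averaging, we get
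\begin{equation} \label{eq_Vrho}
-\Delta + V_\rho(\,\cdot\, + a) \in \ft, \qquad a \in \R^n.
\end{equation}
Difference quotients in $a$ give $\p_j V_\rho \in L$. These functions have polynomial growth if $V$ is tempered.

If $\p_j V_\rho$ were a polynomial of degree $\leq 2$ for all $j$ and $\rho$, then $V$ would be a polynomial of degree $\leq 3$. As $V$ is bounded below, its degree would be $\leq 2$, contrary to (c). Hence Proposition \ref{prop_exp} applies, and $e_\xi \in L$ for some $\xi \neq 0$.

\smallskip
\textbf{Step 4.\ Splitting off the kinetic energy:}
We claim that
\begin{equation} \label{eq_claim}
\eta \cdot \nabla V_\rho \in A_\eta \quad \text{whenever } \eta \neq 0 \text{ and } e_\eta \in L.
\end{equation}
Choose orthonormal coordinates $x = (s,y) \in \R \times \R^{n-1}$ with $\eta \cdot x = |\eta| s$. In this step, periodic means having period $\ell = 2\pi/|\eta|$ in $s$.

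By Proposition \ref{prop_algebra}, $L$ contains all smooth periodic functions of $s$. It also contains $s$, and therefore a primitive of any smooth real periodic function $b(s)$. Let $\Phi$ belong to the flow of $b(s)\p_s$. Then $\Phi(s+\ell) = \Phi(s) + \ell$, and $T_\Phi \in G$ by Proposition \ref{prop_phases}(b). With $c = 1/\Phi'$ we have $T_\Phi \p_s T_\Phi^{-1} = c^{1/2} \p_s c^{1/2}$, whose square is $\p_s c^2 \p_s$ plus a smooth real periodic function of $s$. That function lies in $\ft$. Conjugating $H$ by $T_\Phi$ thus shows that
\begin{equation} \label{eq_HPhi}
-\p_s \, \Phi'(s)^{-2} \, \p_s - \Delta_y + V(\Phi(s), y) \in \ft.
\end{equation}

Let $\Psi$ be the time one map of $\sin(|\eta| s)\p_s$. For an integer $k \geq 1$ and $\theta \in [0,\ell]$, the map
\[
\Phi(s) = k^{-1} \big( \Psi(ks + \theta) - \theta \big)
\]
is the time one map of the periodic field $k^{-1}\sin(|\eta|(ks+\theta))\p_s$. We insert it in \eqref{eq_HPhi}. Applied to a test function, the resulting operator depends continuously on $\theta$ in $L^2$, so we may average over $\theta$. Since $\Psi'(\theta)$ and $\Psi(\theta) - \theta$ are periodic, the average is $-\alpha \p_s^2 - \Delta_y + V_k$, where
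\[
\alpha = \frac1\ell \int_0^\ell \Psi'(\theta)^{-2} \,d\theta, \qquad V_k(s,y) = \frac1\ell \int_0^\ell V\Big(s + \frac{\Psi(\theta) - \theta}{k}, y\Big) \,d\theta.
\]
The positive function $\Psi'$ is nonconstant and has mean $1$, so $\alpha > 1$ by Jensen's inequality. Also $V_k \to V$ in $L^2_{\mathrm{loc}}$ as $k \to \infty$. Hence $-\alpha\p_s^2 - \Delta_y + V \in \ft$. Subtracting $H$ gives $\p_s^2 \in \ft$, and then \eqref{eq_Vrho} yields
\[
-\Delta_y + V_\rho \in \ft.
\]

Now let $\Phi_t$ be the flow of an arbitrary smooth periodic field $b(s)\p_s$. As $T_{\Phi_t}$ commutes with $\Delta_y$, conjugation and subtraction give
\[
V_\rho(\Phi_t(s), y) - V_\rho(s,y) \in L.
\]
Dividing by $t$ and letting $t \to 0$, we find that $b(s)\p_s V_\rho \in L$. The choices $b = \cos(k|\eta|s)$ and $b = \sin(k|\eta|s)$ prove \eqref{eq_claim}.

\smallskip
\textbf{Step 5.\ The algebra separates points:}
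Let $\xi$ be as in Step 3, and let $\Pi$ be the group given by Proposition \ref{prop_algebra}. Define
\[
\Pi^* = \{ \eta \in \R^n \,:\, \eta \cdot h \in 2\pi\Z \text{ for all } h \in \Pi \}, \qquad E = \operatorname{span} \Pi^*.
\]
Then $\xi \in \Pi^*$, so $E \neq \{0\}$. By the duality of closed subgroups of $\R^n$ we also have $E^\perp \subset \Pi$.

Let $\eta \in \Pi^* \setminus \{0\}$. The functions $e_{l\eta} e_{k\xi}$, $k, l \in \Z$, are $\Pi$-periodic and hence lie in $L$. This means that $e_\eta \in L$ and $e_{k\xi} \in A_\eta$ for all $k$. Since $A_\eta$ is an algebra contained in $L$, it follows that $A_\eta \subset A_\xi$. By \eqref{eq_claim}, the function $\eta \cdot \nabla V_\rho$ is $\Pi$-periodic. Taking linear combinations in $\eta$ and letting $\rho$ tend to the Dirac measure, we obtain the distributional identity
\begin{equation} \label{eq_periods}
\eta \cdot \nabla \big( V(\,\cdot\, + h) - V \big) = 0, \qquad \eta \in E, \ h \in \Pi.
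\end{equation}

If $E \neq \R^n$, we can differentiate \eqref{eq_periods} with respect to $h \in E^\perp$. All mixed second derivatives of $V$ between $E$ and $E^\perp$ then vanish, so $V$ is separable. This is excluded by (c), and thus $E = \R^n$.

For $h \in \Pi$, the identity \eqref{eq_periods} now says that $V(\,\cdot\,+h) - V$ is constant. The constant is zero, as one sees by translating through positive and negative multiples of $h$ and using that $V$ is bounded below. If $h \neq 0$, the translates of a nonzero test function by multiples of $h$ are bounded in the graph norm of $H$ and have no convergent subsequence in $L^2$. This contradicts the compactness of the resolvent.

We conclude that $\Pi = \{0\}$, and so $L = C^\infty(\R^n)$. Then $\Delta \in \ft$ by \eqref{eq_Vrho}, and Proposition \ref{prop_full} gives $G = \cU$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor_kalman}]
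The potential $V$ is a tempered well. It is not a polynomial, since a nonconstant polynomial $V_0$ would violate the uniform local bound. Define $G$ as in Step 2, using only controls with values in $F$, and let $F' = \{ \xi \in \R^n : \xi \cdot x \in L \}$. Step 2 shows that $H \in \ft$ and $F \subset F'$.

By Proposition \ref{prop_phases}(a) and (b), $L$ contains the constants and $G$ contains the translations along $F'$. Hence for $\xi \in F'$ and $t > 0$ the space $\ft$ contains
\[
\frac{V(x+t\xi) - V(x)}{t} - \frac t2 \, Q\xi \cdot \xi = Q\xi \cdot x + \frac{V_0(x+t\xi) - V_0(x)}{t}.
\]
The last term tends to zero in $L^2_{\mathrm{loc}}$ as $t \to \infty$. So $QF' \subset F'$, and the hypothesis gives $F' = \R^n$. Now $L$ is admissible, and Steps 3--5 apply without change.
\end{proof}

\begin{Remark}
If $V(x)/|x| \to \infty$, strong fields are not needed in Theorem \ref{thm_wells}. Let the control take values in any set that is not contained in an affine hyperplane, for example in $n+1$ arbitrarily small vectors. Each $H_u$ has compact resolvent, so recurrence makes it a generator of the corresponding group $G$. The differences $H_u - H_{u'}$ give $x_1, \ldots, x_n \in \ft$, and then $H \in \ft$. This is all that Steps 3--5 require.
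\end{Remark}

\section{Non-Gaussian gates} \label{sec_gates}

We recall some facts about Weyl quantization from \cite[Chapters 2 and 4]{Fol89}. Each continuous operator $B: \cS \to \cS'$ has a Weyl symbol $b \in \cS'(\R^{2n})$, which is real if $B$ is symmetric. For $\psi, \chi \in \cS$ one has $(B\psi, \chi) = \langle b, \omega \rangle$, where $\omega \in \cS(\R^{2n})$ is the Wigner function of the pair $\psi, \chi$. The symbol of $W(z)$ is $v \mapsto e^{iz \cdot v}$. Gaussian gates preserve $\cS$, and conjugation by one of them composes the symbol with an affine symplectic map. Every such map occurs in this way.

\begin{proof}[Proof of Theorem \ref{thm_gates}]
\textbf{Step 1.\ Reduction to one phase:}
It is enough to show that $x_1^3$ or $\cos x_1$ belongs to $\ft(\cS)$. Indeed, this function is then a generator by Proposition \ref{prop_trotter}, so it lies in the space $L$ of \eqref{eq_L}. Proposition \ref{prop_phases} with $V=0$ shows that $L$ is admissible, and Proposition \ref{prop_exp} gives $e_\xi \in L$ for some $\xi \neq 0$.

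Linear changes of variables are Gaussian gates. Hence $L$ contains the algebra spanned by all $e_\xi$, $\xi \in \R^n$, and $L = C^\infty(\R^n)$ by the Stone-Weierstrass theorem. Proposition \ref{prop_full} then gives $G = \cU$.

In Steps 2 and 3 we assume (a). The map $B: \cS \to L^2$ is continuous by the closed graph theorem, and we denote its symbol by $b$.

\smallskip
\textbf{Step 2.\ Polynomial symbols:}
Suppose that $b$ is a polynomial of degree $d \geq 3$. Let $P$ be the finite-dimensional space of real polynomials of degree $\leq d$ whose quantizations lie in $\ft(\cS)$. It contains $b$ and all real polynomials of degree $\leq 2$. It is invariant under affine symplectic maps, and hence under differentiation. Therefore it contains a nonzero homogeneous cubic.

The symplectic group acts transitively on nonzero vectors, so we may assume that the coefficient of $x_1^3$ in this cubic is nonzero. Apply the symplectic map that multiplies $x_1$ by $\lambda$ and its dual variable by $\lambda^{-1}$. Dividing by $\lambda^3$ and letting $\lambda \to \infty$ gives $x_1^3 \in P$.

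\smallskip
\textbf{Step 3.\ Other symbols:}
If $b$ is not a polynomial, there is a point $z_0 \neq 0$ in the support of $\hat b$. We will show that
\begin{equation} \label{eq_cos}
W(z_0) + W(-z_0) \in \ft(\cS).
\end{equation}
A symplectic change of variables then gives $\cos x_1 \in \ft(\cS)$. The argument is of the same kind as the proof of the Wiener theorem for operators in \cite{Wer84}.

Any continuous real linear functional on the space of maps $C: \cS \to L^2$ has the form
\[
\Lambda(C) = \re \sum_{j=1}^N (C\psi_j, \chi_j), \qquad \psi_j \in \cS, \ \chi_j \in L^2.
\]
For $w \in \R^{2n}$ let $B_w$ have symbol $b(\,\cdot\, + w)$. This is the conjugate of $B$ by a Weyl operator. Thus $B_w \in \ft(\cS)$, and $w \mapsto B_w\psi_j$ is a continuous map into $L^2$ with polynomial growth. Put
\[
F(w) = \Lambda(B_w), \qquad m(z) = \sum_{j=1}^N (W(z)\psi_j, \chi_j).
\]
The function $m$ is smooth because $\psi_j \in \cS$. We claim that
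\begin{equation} \label{eq_wiener}
2\hat F(z) = \big( m(z) + \overline{m(-z)} \big) \hat b(z)
\end{equation}
in the sense of distributions.

If all $\chi_j$ are in $\cS$, let $\omega$ be the sum of the Wigner functions of the pairs $\psi_j, \chi_j$. Then $F(w) = \langle b(\,\cdot\,+w), \re\omega \rangle$ and $m(z) = \int e^{iz \cdot v}\omega(v) \,dv$, which gives \eqref{eq_wiener}. In general we approximate $\chi_j$ in $L^2$ by Schwartz functions. The corresponding functions $F$ converge in $\cS'$ and the functions $m$ converge in $C^\infty$, so \eqref{eq_wiener} persists.

Suppose now that $\Lambda$ annihilates $\ft(\cS)$. Then $F = 0$, and \eqref{eq_wiener} forces $m(z_0) + \overline{m(-z_0)} = 0$. The real part of this equation reads $\Lambda(W(z_0) + W(-z_0)) = 0$. The Hahn-Banach theorem gives \eqref{eq_cos}, and (a) is proved.

\smallskip
\textbf{Step 4.\ A single gate:}
Assume (b). Let $R_1, \ldots, R_{2n}$ be the operators $x_j$ and $D_j$, and put $B_j = U^* R_j U$. These are generators of $G$, and their domains contain $\cS$ by the finite energy assumption. If some $B_j|_{\cS}$ is not a quadratic Hamiltonian, part (a) applies.

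Otherwise each $B_j$ maps $\cS$ to itself. Then $B_j^2 = U^* R_j^2 U$ is also a generator whose domain contains $\cS$. If the symbol of some $B_j$ has degree exactly $2$, the symbol of $B_j^2$ has degree $4$, and (a) applies again.

It remains to exclude the case where all $B_j$ have affine symbols. They are then essentially self-adjoint on $\cS$, and they obey the same commutation relations as the $R_j$. Their symbols therefore define an affine symplectic map, and there is a Gaussian gate $U_0$ with $U_0^* R_j U_0 = B_j$ for all $j$. The operator $UU_0^*$ commutes with all Weyl operators, so it is a scalar. This makes $U$ Gaussian, contrary to the assumption.
\end{proof}

\begin{Remark}
We end with the limits of the method. It gives no upper bound for the control time or the number of gates. For \eqref{eq_main} the time cannot in general be arbitrarily small \cite{BCT14}.

The growth assumption in Theorem \ref{thm_wells} enters only through Proposition \ref{prop_exp}. We do not know whether it can be dropped when $n \geq 2$, where the theorem of Schwartz fails \cite{Gur75}. Wells with hard walls are not covered, since our argument uses translations of the whole space. Finally, we do not know whether Theorem \ref{thm_gates}(b) holds for gates that take some Schwartz function to a state of infinite energy.
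\end{Remark}

\end{document}
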